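# The growth of Pythagoras numbers of real forms

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $p(n,2d)$ be the least number of squares that suffices to write every sum of squares of real forms of degree $d$ in $n$ variables. We determine $p(n,2d)$ up to an absolute constant factor for all $n\ge 3$ and all $d$: it is comparable to the square root of the dimension of the space of forms of degree $2d$. In particular, for fixed $n$ it grows like $d^{(n-1)/2}$. For $n\ge 4$, Scheiderer [2017] obtained this rate assuming a conjecture of Iarrobino and Kanev on the square of the ideal of general points. We prove that conjecture outside an explicit range of cardinalities, and this is enough to remove the assumption.

We also show that on every real projective variety of dimension $m\ge 2$ with dense real points, the Pythagoras number in degree $2d$ grows like $d^{m/2}$.

---

Let $S=\mathbb C[x_1,\dots,x_n]$ be the homogeneous coordinate ring of $\mathbb P^m$, where $m=n-1$, and set $N_e=\dim S_e=\binom{e+m}{m}$. The *Pythagoras number* $p(n,2d)$ is the least $p$ such that every sum of squares of real forms of degree $d$ in $n$ variables is a sum of $p$ such squares. If $X$ is a real projective variety with homogeneous coordinate ring $R$, then $p(X,2d)$ is defined in the same way, using squares of elements of $R_d$. We call $X$ *totally real* if it is geometrically integral and its real points are Zariski dense.

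Classically $p(n,2)=n$ and $p(2,2d)=2$. Choi, Dai, Lam and Reznick [1982] showed that $p(n,2d)$ is unbounded in $d$ once $n\ge 3$. Choi, Lam and Reznick [1995] proved that $p=p(n,2d)$ satisfies
$$\binom{p+1}{2}\le N_{2d}\le pN_d-\binom p2. \tag{$*$}$$
For fixed $n$ the first inequality gives $p=O(d^{(n-1)/2})$, while the lower bound coming from the second stays bounded as $d\to\infty$.

Scheiderer [2017] showed that $p(3,2d)$ is $d+1$ or $d+2$; see Blekherman-Dunbar-Sinn [2024] for exact values in some small degrees. For $n\ge4$ he showed that $d^{(n-1)/2}$ is the true order of growth, provided that a conjecture of Iarrobino and Kanev [1999] holds. To our knowledge, the unconditional lower bounds for fixed $n$ have until now been only linear in $d$.

In Section 1 we state an unconditional lower bound (Theorem 1.1) and deduce that the first inequality in $(*)$ gives $p(n,2d)$ up to an absolute constant factor (Corollary 1.5). Asymptotically our bound is smaller than Scheiderer's conditional one by a factor $\sqrt2$, and we do not determine the leading constant. The passage from forms through general points to long sums of squares is Scheiderer's. It was extended to arbitrary varieties by Blekherman-Sinn-Smith-Velasco [2022].

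In Section 2 we prove the required part of the Iarrobino-Kanev conjecture (Theorem 1.2). We impose general points one at a time and count the quadratic relations destroyed by each, as in the theory of quadratic persistence of Blekherman-Sinn-Smith-Velasco. The main point is that if a point destroys fewer relations than expected, then the shortfall at the next point is strictly larger, unless it is already very large. Arguments of this shape were used by Ådlandsvik [1988], Nenashev [2017] and Blomenhofer-Casarotti [2023] for sums of general translates of a subspace. In our situation any two of the subspaces meet, and these forced intersections have to be separated from unexpected ones. This is done by a descent statement for linear systems (Lemma 2.2).

In Section 3 we use a finite projection to carry the lower bound over to all totally real varieties.

## 1 Long sums of squares

Fix $n\ge 3$ and $d\ge 2$, and write $V=S_d$ and $N=N_d$. For a subspace $W\subset V$ and a finite set $\Gamma\subset\mathbb P^m$, let $W(-\Gamma)$ be the space of forms in $W$ vanishing on $\Gamma$. Set
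$$\varepsilon=N_{2d}-nN_d+\binom n2 .$$
This is the quadratic deficiency of the Veronese variety. It is nonnegative, as formula (4) below also shows. Let $e_0$ be the least integer $e_0\geq 0$ with $e_0(e_0+1)\ge\varepsilon$.

**Theorem 1.1** *If $n\ge4$ and $d\ge2$, then*
$$p(n,2d)\ \ge\ n+e_0\ \ge\ n-\tfrac12+\sqrt\varepsilon .$$

This follows from a statement about complex points.

**Theorem 1.2** *Suppose $n\ge4$ and $d\ge2$. Let $\Gamma\subset\mathbb P^m$ consist of $s\le N$ general points. Put $U=V(-\Gamma)$ and $e=\dim U-n=N-s-n$.*

*a) If $e\le e_0$, then the multiplication map $\operatorname{Sym}^2U\to S_{2d}$ is injective. The value $e=e_0$ does occur, that is, $n+e_0\le N$.*

*b) If $e\ge2\sqrt\varepsilon$, then the image of this map has dimension $N_{2d}-ns$.*

**Remark 1.3** 1) The image of $\operatorname{Sym}^2U$ consists of forms singular along $\Gamma$. Iarrobino and Kanev conjectured that for $N_{d-1}\le s<N_d$ its dimension is
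$$\min\left\{N_{2d}-ns,\ \binom{N-s+1}2\right\},$$
apart from the three quartic exceptions to the theorem of Alexander-Hirschowitz [1995] on general double points. Theorem 1.2 proves this except in the range $\sqrt\varepsilon<e<2\sqrt\varepsilon$, which we leave open.

2) For $n=4$ and $d=2$ we have $\varepsilon=1$, and Theorem 1.1 gives $p(4,4)\ge5$. This is the true value (Scheiderer [2017]). For a larger example, Theorem 1.1 and $(*)$ give
$$1742\le p(5,100)\le 3032,$$
whereas ternary forms give the lower bound $51$.

3) For $n=3$ the analogue of part a) is known, and we recall it for later use. Take $d+1$ general lines $\ell_i=0$, and let $\Gamma$ be the set of their $N_{d-1}$ intersection points. Each line contains $d$ of the points, so no nonzero form of degree $d-1$ vanishes on $\Gamma$. Thus $\Gamma$ imposes independent conditions in degrees $d-1$ and $d$, and $U$ has the basis $F/\ell_0,\dots,F/\ell_d$, where $F=\prod\ell_i$.

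Suppose that $\sum_{i\le j}c_{ij}/(\ell_i\ell_j)=0$. The double poles give $c_{ii}=0$. Multiplying by $\ell_i\ell_j$ and evaluating at $\ell_i=\ell_j=0$ then gives $c_{ij}=0$. So $\dim U=d+1$, and $\operatorname{Sym}^2U\to S_{2d}$ is injective.

The link with sums of squares is the following lemma of Scheiderer and Blekherman-Sinn-Smith-Velasco. We include the proof.

**Lemma 1.4** *Let $X$ be a totally real projective variety with homogeneous coordinate ring $R$. Let $\Delta$ be a finite set of complex points of $X$, and let $U\subset R_d\otimes\mathbb C$ be the space of forms vanishing on $\Delta$. If $\operatorname{Sym}^2U\to R_{2d}\otimes\mathbb C$ is injective, then $p(X,2d)\ge\dim U$.*

*Proof.* After discarding points we may assume that $\Delta$ imposes independent conditions on $R_d\otimes \mathbb C$. The tuples in $X^{|\Delta|}$ that impose independent conditions and give an injective multiplication map form a nonempty Zariski open set. So we may assume that the points of $\Delta$ are real.

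Let $f_1,\dots,f_k$ be a real basis of $U$, and suppose that $\sum f_i^2=\sum_{l=1}^p g_l^2$ with $g_l\in R_d$. Each $g_l$ vanishes on $\Delta$, so it lies in $U$. By injectivity the equality holds in $\operatorname{Sym}^2U$. There the left side has rank $k$, so $p\ge k$. ∎

*Proof of Theorem 1.1.* Apply Lemma 1.4 to Theorem 1.2 a) with $e=e_0$. The second inequality holds because $(e_0+\frac12)^2>\varepsilon$. ∎

**Corollary 1.5** *There is an absolute constant $\gamma>0$ such that for all $n\ge3$ and $d\ge1$,*
$$\gamma\sqrt{N_{2d}}\ \le\ p(n,2d)\ <\ \sqrt{2N_{2d}} .$$
*For fixed $n\ge4$,*
$$\sqrt{\frac{2^{n-1}-n}{(n-1)!}}\ \le\ \liminf_{d\to\infty}\frac{p(n,2d)}{d^{(n-1)/2}}\ \le\ \limsup_{d\to\infty}\frac{p(n,2d)}{d^{(n-1)/2}}\ \le\ \sqrt{\frac{2^{n}}{(n-1)!}} .$$

*Proof.* The upper bounds come from $(*)$. The asymptotic lower bound follows from Theorem 1.1, since $N_e\sim e^{n-1}/(n-1)!$.

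It remains to find $\gamma$. If $d=1$, then $p=n\ge\sqrt{N_2}$. If $n=3$, then $p\ge d+1\ge\sqrt{N_{2d}/2}$. In the other cases $p\ge\sqrt\varepsilon$.

The ratio $N_{2d}/N_d=\prod_{i=1}^m\frac{2d+i}{d+i}$ increases with $d$, and for $d=2$ it equals $(n+2)(n+3)/12$. Hence $\varepsilon\ge(1-12/n)N_{2d}$, which settles all $n\ge24$. For each $n$ with $4\le n\le23$, the ratio $\varepsilon/N_{2d}$ tends to $1-n2^{1-n}\ge\frac12$ as $d\to\infty$. So $\varepsilon\geq N_{2d}/3$ for all but finitely many of the remaining pairs $(n,d)$, and for these we use $p\ge1$. ∎

## 2 Quadratic relations among forms through general points

We identify $\operatorname{Sym}^2V$ with the space of symmetric forms $Q(x,y)$ of bidegree $(d,d)$. Multiplication becomes the surjection $Q\mapsto Q(x,x)$ onto $S_{2d}$, and we call its kernel $K$. The subspace $\operatorname{Sym}^2V(-\Gamma)$ consists of those $Q$ with $Q(u,\cdot)=0$ for all $u\in\Gamma$.

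For a subspace $A\subset\operatorname{Sym}^2V$ and a point $x\in\mathbb P^m$, put
$$A(\Gamma)=A\cap\operatorname{Sym}^2V(-\Gamma),\qquad A(\Gamma;x)=\{Q(x,\cdot)\mid Q\in A(\Gamma)\}\subset V(-\Gamma).$$
Let $\rho_j(A)$ be the dimension of $A(\Gamma;x)$ when $\Gamma$ consists of $j$ general points and $x$ is general. The kernel of $A(\Gamma)\to A(\Gamma;x)$ is $A(\Gamma\cup x)$. So for $j$ general points,
$$\dim A-\dim A(\Gamma)=\sum_{i<j}\rho_i(A).\tag1$$

**Lemma 2.1** *We have $\rho_j(A)=0$ if and only if $A(\Gamma)=0$ for $j$ general points $\Gamma$. If $\rho_j(A)>0$, then $\rho_{j+1}(A)\le\rho_j(A)-1$.*

*Proof.* A form with $Q(x,\cdot)=0$ for general $x$ is zero, which gives the first statement. For the second, $A(\Gamma\cup u;x)$ is contained in $A(\Gamma;x)(-u)$. For general $u$ the latter is a hyperplane in $A(\Gamma;x)$. ∎

When equality holds, the next lemma will show that the spaces $A(\Gamma;x)$ are all cut from one linear system independent of $\Gamma$.

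**Lemma 2.2** *Let $j\ge0$ and $\rho\ge2$. Let*
$$D:(\mathbb P^m)^j\dashrightarrow \operatorname{Gr}(\rho,V),\qquad D':(\mathbb P^m)^{j+1}\dashrightarrow\operatorname{Gr}(\rho-1,V)$$
*be rational maps, each invariant under permutations of the points. Suppose that $D(\Gamma)\subset V(-\Gamma)$ and $D'(\Gamma,u)=D(\Gamma)(-u)$ for general $(\Gamma,u)$. Then there is a subspace $W\subset V$ of dimension $\rho+j$ such that $D(\Gamma)=W(-\Gamma)$ for general $\Gamma$.*

*Proof.* We use induction on $j$, the case $j=0$ being trivial. Let $j\geq 1$, and let $(\Gamma_0,u,v,w)$ be general, where $\Gamma_0$ has $j-1$ points. Write $D_u=D(\Gamma_0,u)$, and similarly for $v$ and $w$. The symmetry of $D'$ gives
$$D_u(-v)=D_v(-u).$$
This space is a hyperplane in both $D_u$ and $D_v$. All forms in $D_v$ vanish at $v$, but not all forms in $D_u$ do. Therefore $\dim(D_u+D_v)=\rho+1$.

Since $\rho\ge2$, the space $D_w(-u)$ is nonzero, so it does not vanish identically at the general point $v$. Thus $D_w(-u)$ and $D_w(-v)$ are distinct hyperplanes of $D_w$, and
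$$D_w=D_w(-u)+D_w(-v)=D_u(-w)+D_v(-w)\subset D_u+D_v .$$
It follows that $D_u+D_v=D_u+D_w$. So this space is independent of $v$, and by symmetry it is independent of $u$. Call it $E(\Gamma_0)$.

Then $E$ is a symmetric rational map to $\operatorname{Gr}(\rho+1,V)$, and $E(\Gamma_0)\subset V(-\Gamma_0)$. The space $E(\Gamma_0)(-u)$ contains $D_u$ and does not contain $D_v$, so it equals $D_u$. Hence the pair $(E,D)$ satisfies the hypotheses with $j-1$ and $\rho+1$ in place of $j$ and $\rho$. By induction $E(\Gamma_0)=W(-\Gamma_0)$ with $\dim W=\rho+j$. Then $D(\Gamma_0,u)=W(-\Gamma_0)(-u)$, as required. ∎

Let $J$ be the least integer such that $K(\Gamma)=0$ for $J$ general points. This is the quadratic persistence of the Veronese variety, and $1\le J\le N$. Write $V(-ax)$ for the space of forms vanishing to order at least $a$ at $x$. For $1\le a\le d$ it has codimension $N_{a-1}$ in $V$. Set
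$$K_a=\{Q\in\operatorname{Sym}^2V\mid Q(x,\cdot)\in V(-ax)\text{ for all }x\}.$$

By Pieri's formula, $V\otimes V$ is the direct sum of the pairwise nonisomorphic irreducible $\mathrm{GL}_n$-modules $\mathbb S_{(2d-i,i)}$ for $0\le i\le d$. The $i$-th summand is generated by
$$(x_1y_2-x_2y_1)^i(x_1y_1)^{d-i}.$$
This form vanishes to order exactly $i$ along the diagonal, and it is symmetric exactly when $i$ is even. Since $K_a$ is a submodule,
$$K_a=\bigoplus_{a\le i\le d,\ i\text{ even}}\mathbb S_{(2d-i,i)} .\tag2$$

In particular $K=K_1=K_2$, so $\rho_0(K)\le N-n$. We measure the shortfall at the $j$-th step by
$$\mu_j=N-n-j-\rho_j(K)\qquad(0\le j<J),$$
and we put $\kappa=N-J-n$. Lemma 2.1 and the inequality $\rho_{J-1}(K)\ge1$ give
$$0\le\mu_0\le\mu_1\le\dots\le\mu_{J-1}\le\kappa.\tag3$$

Let $h(j)$ be the dimension of the image of $\operatorname{Sym}^2V(-\Gamma)$ in $S_{2d}$, for $j$ general points. For $j<J$ we have
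$$h(j)-h(j+1)=N-j-\rho_j(K)=n+\mu_j.$$
Moreover $h(0)=N_{2d}$ and $h(J)=\binom{n+\kappa+1}2$. Summing over $j<J$ and rearranging gives
$$\varepsilon=\binom{\kappa+1}2+\sum_{j<J}\mu_j .\tag4$$

To bound $\kappa$ from below we must therefore control repetitions in the sequence (3).

**Proposition 2.3** *Suppose $n\ge4$. If $j+1<J$ and $\mu_j=\mu_{j+1}=\mu>0$, then $\mu(\mu+1)\ge\varepsilon$.*

We first need a numerical estimate. It involves the quantity
$$G(c,m)=\frac{N_c^2}{N_{2c}}=\prod_{i=1}^m\frac{(c+i)^2}{i(2c+i)},$$
which increases with both $c$ and $m$.

**Lemma 2.4** *Let $m\ge3$, let $c\ge3$ be odd, let $t\ge2$, and put $d=c+t-1$. If $N_c^2<N_{2d}$, then*
$$\frac{N_{d+t}}{N_d}\ \ge\ \frac{c+2t}{2t+1}\cdot\frac{2c+m-1}{c}.\tag5$$

*Proof.* The left side of (5) is $\prod_{i=1}^m\bigl(1+\frac t{d+i}\bigr)$. Replacing $m$ by $m+1$ multiplies it by $1+\frac t{c+t+m}$, and multiplies the right side by the smaller number $1+\frac1{2c+m-1}$. So if (5) holds for some $m$, it holds for all larger $m$.

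*Case 1: $t\ge c+1$.* We check (5) for $m=3$. By convexity of $z\mapsto\log(1+t/z)$, the left side is at least $\bigl(1+\frac t{d+2}\bigr)^3\ge\frac{27}8$. The right side is at most
$$\frac{3c+2}{2c+3}\cdot\frac{2c+2}c=3+\frac{c+4}{c(2c+3)}\le3+\frac7{27}<\frac{27}8 .$$

*Case 2: $t\le c$ and $c\ge5$.* Put $u=d-c=t-1$. By hypothesis the product
$$\frac{N_{2d}}{N_c^2}=\prod_{i=1}^m\frac{i(i+2d)}{(i+c)^2}$$
has a factor greater than $1$. This forces $2um>c^2$. Since $u\le c-1$, we get $m\ge4$.

Because $d\le2c$,
$$\Bigl(\frac{N_{d+u}}{N_d}\Bigr)^2=\prod_{l=1}^u\Bigl(1+\frac m{d+l}\Bigr)^2\ge\prod_{l=1}^{2u}\Bigl(1+\frac m{2c+l}\Bigr)=\frac{N_{2d}}{N_{2c}}>G(c,m)\ge G(c,4).$$
Put $q=d+t=c+2t-1$, so that $N_{d+t}=N_{d+u}(q+m)/q$. It now suffices to prove $G(c,4)\ge\Theta^2$, where
$$\Theta=\frac{q(q+1)}{(2t+1)c}\cdot\frac{2c-1+m}{q+m}.$$

If $q\le2c-1$, the second factor is at most $(2c-1)/q$. In this case
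$$\Theta\le\frac{2(c+2t)}{2t+1}\le\frac{2(c+4)}5.$$
If $q>2c-1$, the second factor is at most $1$, and the first increases with $t$ in this range. Taking $t=c$ gives $\Theta\le3(3c-1)/(2c+1)$.

For $c=5$ we obtain $\Theta^2\le(42/11)^2<15$, while $G(5,4)=126^2/1001>15$. For $c\ge7$ we obtain
$$\Theta^2\le\max\left\{\frac{81}4,\ \frac{4(c+4)^2}{25}\right\}\le\frac1{16}\binom{c+4}4\le G(c,4).$$
The middle inequality holds at $c=7$ and hence for all larger $c$. The last one follows from $(c+i)/(2c+i)\ge\frac12$.

*Case 3: $c=3$ and $t\in\{2,3\}$.* For $t=2$, inequality (5) is equivalent to $m\ge8$. The hypothesis $N_3^2<N_8$ excludes $m=3,\dots,7$, for which the pairs $(N_3,N_8)$ are
$$(20,165),\ (35,495),\ (56,1287),\ (84,3003),\ (120,6435).$$
For $t=3$, inequality (5) reads $(m+6)(m+7)(m+8)\ge144(m+5)$, which holds for $m=4$. The hypothesis excludes $m=3$, where $N_3^2=400>286=N_{10}$. ∎

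*Proof of Proposition 2.3.* Fix $x=(1:0:\dots:0)$. Since $\mathrm{GL}_n$ acts transitively on $\mathbb P^m$ and preserves $K$, the spaces $K(\Gamma;x)$ have their generic dimension for general $\Gamma$.

Put $\rho=\rho_j(K)$. The hypothesis says that $\rho_{j+1}(K)=\rho-1\geq 1$. So the inclusion in the proof of Lemma 2.1 is an equality:
$$K(\Gamma\cup u;x)=K(\Gamma;x)(-u)$$
for general $(\Gamma,u)$ with $|\Gamma|=j$. By Lemma 2.2 there is a subspace $W\subset V$ of codimension $N-\rho-j=n+\mu$ such that $K(\Gamma;x)=W(-\Gamma)$ for general $\Gamma$.

As $\Gamma$ runs through any dense open set, the spaces $W(-\Gamma)$ span $W$. Indeed, in the basis of $W$ dual to $\rho+j$ general points, each element vanishes at $j$ of those points. It follows that $W$ is invariant under the stabilizer of $x$ in $\mathrm{GL}_n$.

The summands $x_1^{d-i}\,\mathbb C[x_2,\dots,x_n]_i$ of $V$ are irreducible and pairwise nonisomorphic under $\mathrm{GL}_{n-1}$. The derivations $x_l\,\partial/\partial x_1$ with $l\ge2$ belong to the Lie algebra of the stabilizer, and they map the $i$-th summand nontrivially to the next one for $i<d$. Hence $W=V(-ax)$ for some $a\le d$, and
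$$N_{a-1}=n+\mu.$$
As $\mu>0$, we have $a\ge3$.

Moving $x$ by $\mathrm{GL}_n$, we see that $K(\Gamma;x)\subset V(-ax)$ for a general pair $(\Gamma,x)$. Thus $K(\Gamma)\subset K_a$ for general $\Gamma$. If $a$ were odd, (2) would give $K_a=K_{a+1}$, and so $W\subset V(-(a+1)x)$, which is false. Therefore $a=c+1$ with $c$ odd and $3\le c\le d-1$.

We now compare $A=K_{c-1}$ and $B=K_{c+1}$. We have $B\subset A\subset K$, and $A(\Gamma)=B(\Gamma)=K(\Gamma)\neq 0$ for $j$ general points. So
$$\rho_j(B)=\rho=N-j-N_c,\qquad\text{while}\qquad\rho_0(A)\le N-N_{c-2}.$$
By Lemma 2.1, for all $i\le j$,
$$\rho_i(B)\ge N-i-N_c,\qquad\rho_i(A)\le N-i-N_{c-2}.$$
Subtracting (1) for $B$ from (1) for $A$, and using $j<N$, we get
$$\dim A/B\le j\,(N_c-N_{c-2})<N_d\,(N_c-N_{c-2}).\tag6$$

Put $t=d-c+1\geq 2$ and $M=N_{c-1}-N_{c-2}$. By (2) we have $A/B\cong\mathbb S_{(d+t,\,c-1)}$, and Pieri's formula gives
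$$\dim A/B=N_{d+t}N_{c-1}-N_{d+t+1}N_{c-2}=\frac{2t+1}{c+2t}\,N_{d+t}\,M .$$
Also $N_c-N_{c-2}=M(2c+m-1)/c$. Thus (6) says exactly that (5) fails. By Lemma 2.4,
$$n+\mu=N_c\ge z,\qquad\text{where } z=\sqrt{N_{2d}}.$$

Finally, $d\ge4$. This gives $z\ge\sqrt{N_4}\ge n$. It also gives $2z\le N$, because $G(d,m)\ge G(4,3)=35^2/165>4$. Hence
$$\mu(\mu+1)\ge(z-n)(z-n+1)=N_{2d}-(2n-1)z+n(n-1)\ge\varepsilon .\qquad∎$$

*Proof of Theorem 1.2.* a) Suppose first that the positive terms of (3) are distinct. Their sum is then at most $\binom{\kappa+1}2$, and (4) gives $\kappa(\kappa+1)\ge\varepsilon$. If instead a positive value $\mu$ is repeated, then $\kappa\ge\mu$, and Proposition 2.3 gives the same inequality.

In both cases $\kappa\ge e_0$, so $n+e_0\le N$. If $e\le e_0$, then $s\ge J$, and therefore $K(\Gamma)=0$.

b) Let $\ell$ be the number of positive terms among the $\mu_j$. We claim that
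$$\sum_{j<J}\mu_j\ge\binom{\ell+1}2.$$
This is clear if they are distinct. Otherwise let $\mu$ be the least repeated positive value, so that the $i$-th positive term is at least $\min(i,\mu)$. If $\ell>\mu$, then (4) and $\kappa\ge\mu$ give $\varepsilon>\mu(\mu+1)$, contrary to Proposition 2.3. So $\ell\le\mu$, and the claim follows.

By (4) we now have
$$\varepsilon\ge\frac{\kappa^2+\ell^2}2\ge\frac{(\kappa+\ell)^2}4.$$
If $e\ge2\sqrt\varepsilon$, then $e\ge\kappa+\ell$, that is, $s\le J-\ell$. By (3), $\mu_j=0$ for all $j<s$. Hence $h(s)=N_{2d}-ns$. ∎

## 3 Sums of squares on other varieties

Let $k(n,d)=N-J$, with $J$ as in Section 2. We have shown that $k(n,d)\ge n+e_0$ for $n\ge4$. By Remark 1.3, 3) and semicontinuity, $k(3,d)\ge d+1$. These numbers bound the Pythagoras numbers of every totally real variety of dimension $n-1$.

**Theorem 3.1** *If $X\subset\mathbb P^r$ is a totally real variety of dimension $m\ge2$, then*
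$$p(X,2d)\ge k(m+1,d)\qquad\text{for all }d\ge2.$$

*Proof.* We first note that $J\ge N_{d-1}$. Given $N_{d-1}-1$ points of $\mathbb P^m$, choose independent linear forms $\ell_1,\ell_2$ vanishing at one of them. Choose independent forms $g_1,g_2$ of degree $d-1$ vanishing at the others. Then
$$\bigl(\ell_1(x)\ell_2(y)-\ell_2(x)\ell_1(y)\bigr)\bigl(g_1(x)g_2(y)-g_2(x)g_1(y)\bigr)$$
is a nonzero quadratic relation among the forms of degree $d$ through all the points. Consequently a set $\Gamma$ of $J$ general points lies on no hypersurface of degree $d-1$.

We now work over $\mathbb C$. Let $\pi:X\to\mathbb P^m$ be a finite linear projection, of degree $\delta$. Let $\varphi:\tilde X\to\mathbb P^m$ be its composite with a resolution of singularities, and put $H=\varphi^*\mathcal O(1)$.

For $\eta\in H^0(K_{\tilde X}+mH)$ and $f\in H^0(eH)$, the trace of $f\eta$ lies in
$$H^0(\omega_{\mathbb P^m}(m+e))=S_{e-1}.$$
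At a general point $y$, with fiber $\{y_1,\dots,y_\delta\}$, its value is $\sum_if(y_i)\eta(y_i)$. Here we use that $\varphi$ is étale at the $y_i$ to identify the fibers of the line bundles involved.

Taking $f=1$ shows that the vectors $(\eta(y_i))_i$ have coordinate sum zero. We claim that they fill this hyperplane. Let $C$ be the preimage of a general line through $y$. By Bertini's theorem it is a smooth connected curve. The divisor $H$ is nef and big on $\tilde X$ and on its successive general sections by members of the linear system defining $\varphi$. So adjunction and Kawamata-Viehweg vanishing (Lazarsfeld [2004], Theorem 4.3.1) show that
$$H^0(K_{\tilde X}+mH)\to H^0(K_C+H)$$
is surjective. By Riemann-Roch, the restriction of $H^0(K_C+H)$ to the fiber has rank $\delta-1$. This proves the claim.

Let $f$ be a form of degree $d$ on $X$ vanishing on $\pi^{-1}(\Gamma)$. For every $\eta$, the trace of $f\eta$ is a form of degree $d-1$ vanishing on $\Gamma$, so it is zero. By the claim, $f$ is constant on general fibers. Hence $f$ is the pullback of the form $\delta^{-1}\operatorname{Tr}f\in S_d$.

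The forms of degree $d$ on $X$ that vanish on $\pi^{-1}(\Gamma)$ are therefore exactly $\pi^*V(-\Gamma)$. This space has dimension $k(m+1,d)$ and has no quadratic relations. Lemma 1.4 completes the proof. ∎

**Corollary 3.2** *If $X$ is a totally real projective variety of dimension $m\ge2$, then there are constants $\gamma_1,\gamma_2>0$ such that*
$$\gamma_1d^{m/2}\le p(X,2d)\le\gamma_2d^{m/2}\qquad\text{for all }d\ge1.$$
*The constant $\gamma_1$ depends only on $m$.*

*Proof.* The lower bound follows from Theorem 3.1 and the estimates for $k(m+1,d)$ above, as in Corollary 1.5. For the upper bound, the first inequality of $(*)$ holds on $X$ in the form $\binom{p+1}2\le\dim R_{2d}$ (Blekherman-Sinn-Smith-Velasco [2022]), and $\dim R_{2d}=O(d^m)$. ∎

## References

B. Ådlandsvik: Varieties with an extremal number of degenerate higher secant varieties, *J. Reine Angew. Math.* **392** (1988), 16–26.

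J. Alexander, A. Hirschowitz: Polynomial interpolation in several variables, *J. Algebraic Geom.* **4** (1995), 201–222.

G. Blekherman, A. Dunbar, R. Sinn: Pythagoras numbers for ternary forms, preprint 2024.

G. Blekherman, R. Sinn, G. G. Smith, M. Velasco: Sums of squares and quadratic persistence on real projective varieties, *J. Eur. Math. Soc.* **24** (2022), 925–965.

A. T. Blomenhofer, A. Casarotti: Nondefectivity of invariant secant varieties, preprint 2023.

M. D. Choi, Z. D. Dai, T. Y. Lam, B. Reznick: The Pythagoras number of some affine algebras and local algebras, *J. Reine Angew. Math.* **336** (1982), 45–82.

M. D. Choi, T. Y. Lam, B. Reznick: Sums of squares of real polynomials, *Proc. Sympos. Pure Math.* **58**, Part 2 (1995), 103–126.

A. Iarrobino, V. Kanev: *Power Sums, Gorenstein Algebras, and Determinantal Loci*, Lecture Notes in Math. **1721**, Springer, 1999.

R. Lazarsfeld: *Positivity in Algebraic Geometry I*, Springer, 2004.

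G. Nenashev: A note on Fröberg's conjecture for forms of equal degrees, *C. R. Math. Acad. Sci. Paris* **355** (2017), 272–276.

C. Scheiderer: Sum of squares length of real forms, *Math. Z.* **286** (2017), 559–570.
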